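# Kelley's Method: Polylogarithmic Complexity without Smoothness or Error Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how the worst-case complexity of Kelley's cutting-plane method depends on the accuracy $\epsilon$ in a fixed dimension $d$. The known general bounds are $O(\epsilon^{-d})$ from above and $\Omega(\log(1/\epsilon))$ from below. We show that the method is polylogarithmic on every Lipschitz convex problem, provided that its master problems have unique solutions or that ties are broken by a fixed rule, such as the lexicographic one.

(a) For convex programs in Kelley's original form, the complexity is $\Theta(\log^d(1/\epsilon))$. (b) For minimizing a non-smooth convex function with $d\ge2$, it is $\Theta(\log^{d+1}(1/\epsilon))$. (c) The fully corrective Frank–Wolfe method needs $O(\log^{d+1}(1/\epsilon))$ iterations for every differentiable convex objective and every compact convex set.

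The proof is stage-wise, like the analysis of the restarted subgradient method, but concerns an algorithm that never restarts. After any chosen iteration, only logarithmically many cuts are well scaled relative to the current violations, and every iterate is identified by a short chain of such cuts.

## 1. Introduction

Consider the convex program

$$\min_{x\in\Omega}\ \varphi(x)\quad\text{subject to}\quad h(x)\le0, \tag{1}$$

where $\Omega\subset\mathbb R^d$ is compact and convex, $\varphi$ is a known convex function, and the convex function $h$ is accessed through values and subgradients. The method of Kelley (1960) and Cheney and Goldstein (1959) replaces $h$ by the linearizations collected so far. It solves this *master problem*, linearizes $h$ at the solution, and repeats. The same scheme underlies Benders decomposition, the L-shaped method and, by duality, the fully corrective Frank–Wolfe method.

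The worst-case complexity of this scheme has, to our knowledge, remained open. Let $G$ bound the subgradients and let $D$ bound the diameter of $\Omega$. A packing argument shows that $(1+2GD/\epsilon)^d$ iterations suffice. The standard lower bound, stated for minimizing a convex function, is $c^d\log(1/\epsilon)$ with $c>1$ (Nesterov, 2004, Section 3.3.2). The dependence on $d$ is therefore exponential, but the two bounds are exponentially far apart in $\epsilon$.

We close this gap for every fixed dimension. Write $\kappa=GD/\epsilon$, and let the subscript in $O_d$ and $\Theta_d$ indicate constants that depend only on $d$. Under consistent tie-breaking (Assumption 1), the results are as follows.

- For (1), Kelley's method stops after $O_d(\log^d\kappa)$ oracle calls. A problem on a cube requires $(\log_2\kappa/(4d))^d$ calls.
- For minimizing a Lipschitz convex function, the worst-case complexity is $\Theta_d(\log^{d+1}\kappa)$ when $d\ge2$. In particular, the method does not converge linearly at a rate uniform over this class, even in the plane.
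- The fully corrective Frank–Wolfe method and a restarted level method need $O_d(\log^{d+1}\kappa)$ iterations.
- Some condition on ties is necessary. If an adversary selects among master solutions, polynomially many iterations in $1/\epsilon$ can occur.

Our argument has a parallel in the analysis of the restarted subgradient (RSG) method by Yang and Lin (2018). Let $B_\epsilon$ be the largest distance from the $\epsilon$-level set to the optimal set. They show that the work per stage is governed by $GB_\epsilon/\epsilon$, which is a slope times a distance divided by a gap. When this ratio is bounded, each stage takes bounded work and there are logarithmically many stages.

RSG needs an error bound to keep the ratio bounded. We impose a similar, affine-invariant requirement on individual cuts, and call a cut *balanced* if it meets it. Optimality in the master problem then replaces the error bound: wherever we restart the analysis, a balanced cut helps to determine the current iterate. At most $d$ nested restarts are needed, and each costs one logarithm.

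Section 2 discusses earlier work, and Section 3 proves the key lemma. Section 4 gives the generic complexity bound, which Section 5 applies to three further methods. Section 6 contains the lower bounds. Sections 7 and 8 discuss the assumptions and conclude.

## 2. Related Work

Bounds of order $\epsilon^{-d}$ come from the observation that the iterates are $\epsilon/G$ apart. This argument also appears in the analysis of cutting-set methods (Mutapcic and Boyd, 2009) and of dual dynamic programming (Lan, 2022; Zhang and Sun, 2022). Our bound uses packing only within a stage, in coordinates adapted to that stage.

Faster rates are known under additional structure. With a strongly convex known term, the cutting-plane method needs $O(1/\epsilon)$ iterations (Teo et al., 2010). The fully corrective Frank–Wolfe method has the same bound for smooth objectives (Jaggi, 2013). It converges linearly for smooth, strongly convex objectives on polytopes, at a rate that depends on the polytope (Lacoste-Julien and Jaggi, 2015; see also Zhou et al., 2018). In one dimension, Kelley's method for (1) is Newton's method on a convex function, and a logarithmic bound follows from the argument of Radzik (1992).

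Another line of work changes the algorithm. Level methods (Lemaréchal et al., 1995; Kiwiel, 1995; Lan, 2015) and the variant of Drori and Teboulle (2016) attain the dimension-free bound $O(\epsilon^{-2})$. Recent bundle methods improve on it under growth conditions or piecewise smoothness (Jiang et al., 2026; Lin and Zhang, 2026). We assume neither property.

The proofs, which like RSG use stages, borrow three familiar devices. Small bases for convex programs come from Helly's theorem, as in Amenta (1994). The determinant-doubling exchange is the one used for barycentric spanners (Awerbuch and Kleinberg, 2008). The lower bounds force an algorithm through the states of a counter, in the spirit of Klee and Minty (1972).

## 3. Preliminaries

**Algorithm 1 (Kelley's method).** For $k=1,2,\dots$:

1. Let $x_k$ minimize $\varphi$ over $\{x\in\Omega:\ell_j(x)\le0\text{ for all }j<k\}$. If this set is empty, report that (1) is infeasible.
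2. Obtain $h(x_k)$ and $u_k\in\partial h(x_k)$. If $h(x_k)\le\epsilon$, return $x_k$.
3. Add the cut $\ell_k(x)=h(x_k)+\langle u_k,x-x_k\rangle$.

A returned point violates the constraint by at most $\epsilon$, and its objective value is at most the optimal value of (1).

**Assumption 1.**

**a.** The set $\Omega$ is nonempty, compact and convex with diameter at most $D$. The function $\varphi$ is convex and continuous, and the returned subgradients have norm at most $G$.

**b.** There is a fixed list $\psi=(\psi_1,\dots,\psi_r)$ of convex functions such that every iterate is the unique lexicographic minimizer of $(\varphi,\psi)$ in its master problem.

**Remark.** Part b holds with an empty list whenever the master solutions are unique, for example when $\varphi$ is strictly convex. It can always be enforced by taking $\psi(x)=x$ or $\psi(x)=\|x\|_2^2$.

The analysis uses only the following properties of a run.

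**Definition 1.** Let $0<\epsilon\le M$ and $\rho\ge1$. Consider points $x_1,\dots,x_N\in\mathbb R^d$ and affine functions $\ell_1,\dots,\ell_N$, with *violations* $v_k=\ell_k(x_k)$. They form an *$(\epsilon,M,\rho)$-cut sequence* if:

- **(C1)** $v_i\ge\epsilon$ and $|\ell_j(x_i)|\le M$ for all $i,j$.
- **(C2)** $\ell_j(x_i)\le0$ for $j<i$, and $\ell_j(x_i)\le\rho v_i$ for all $i,j$.
- **(C3)** For each $2\le k\le N$, no point of $\operatorname{conv}\{x_1,\dots,x_{k-1}\}$ satisfies all of $\ell_1\le0,\dots,\ell_{k-1}\le0$.

The second part of (C2) says that each cut is most violated at its own query point, up to the factor $\rho$. Linearizations of one convex function satisfy it with $\rho=1$. Condition (C3) is the only place where tie-breaking enters.

**Lemma 1.** *Let $X$ be convex and let $\Phi:X\to\mathbb R^r$ have convex components. Suppose that $\ell_k(x_k)>0$, and that $x_k$ is the unique lexicographic minimizer of $\Phi$ on $X_k=\{x\in X:\ell_j(x)\le0\text{ for }j<k\}$, for every $k\le N$. Then (C3) holds.*

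*Proof.* Let $i<k$. We have $x_k\in X_i$, and $x_k\ne x_i$ because $\ell_i(x_k)\le0<\ell_i(x_i)$. Hence $\Phi(x_i)<_{\rm lex}\Phi(x_k)$.

For a convex combination $\bar x=\sum_{i<k}\lambda_ix_i$, convexity gives $\Phi(\bar x)\le\sum_i\lambda_i\Phi(x_i)$ componentwise. A convex combination of vectors lexicographically below $\Phi(x_k)$ is again below it. Thus $\Phi(\bar x)<_{\rm lex}\Phi(x_k)$, and so $\bar x\notin X_k$. Since $\bar x\in X$, it violates one of the cuts. ∎

We now define the analogue of a bounded ratio $GB_\epsilon/\epsilon$.

**Definition 2.** Fix a *restart index* $a$. An index $j\ge a$ is *balanced from $a$* if

$$|\ell_j(x_i)|\le d\rho\,v_i\qquad\text{for all }a\le i\le j. \tag{2}$$

Let $\mathcal B(a)$ be the set of such indices.

The next lemma is the key to the upper bound.

**Lemma 2.** *In a cut sequence, every $k\in\{2,\dots,N\}$ has a set $I_k\subseteq\{1,\dots,k-1\}$ with $|I_k|\le d$ such that*

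$$I_k\cap\mathcal B(a)\ne\emptyset\qquad\text{for every }a\in\{1,\dots,k-1\}.$$

*Proof.* Let $S=\operatorname{conv}\{x_1,\dots,x_{k-1}\}$ and $H_j=\{x:\ell_j(x)\le0\}$. By (C3), the convex sets $S,H_1,\dots,H_{k-1}$ have empty intersection. By Helly's theorem, some $d+1$ or fewer of them have empty intersection. This subfamily includes $S$, because $x_k$ lies in all the $H_j$ with $j<k$. Let $I_k$ index its remaining members.

Fix $a<k$, and put $W=\operatorname{conv}\{x_a,\dots,x_{k-1}\}$ and $J=\{j\in I_k:j\ge a\}$. We have $W\subseteq S$, and (C2) gives $W\subseteq H_j$ for all $j<a$. Therefore $J$ is nonempty and $\max_{j\in J}\ell_j>0$ on $W$. The minimax theorem gives weights $\lambda_j\ge0$, summing to one, such that

$$\sum_{j\in J}\lambda_j\ell_j(x_i)>0\qquad(a\le i<k).$$

Choose $j\in J$ with $\lambda_j\ge1/d$. Every other cut is at most $\rho v_i$ at $x_i$, so

$$-(d-1)\rho v_i\ \le\ -\frac{1-\lambda_j}{\lambda_j}\,\rho v_i\ \le\ \ell_j(x_i)\ \le\ \rho v_i\qquad(a\le i<k).$$

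Since $j<k$, this implies (2). ∎

The set $\mathcal B(a)$ does not depend on $k$, and $I_k$ does not depend on $a$. The counting argument uses both facts.

## 4. Restarted Analysis and the Generic Complexity of Kelley's Method

For $\kappa\ge1$, define

$$K_d(\kappa,\rho)=\bigl(5d(d+1)\rho\bigr)^{d+1}\bigl(1+(d+1)\log_2\kappa\bigr),\qquad T_d(\kappa,\rho)=2K_d(\kappa,\rho)^d .$$

We first count the balanced cuts. As in RSG, the count is a bounded amount of work per stage times a logarithmic number of stages.

**Lemma 3.** *If the points of an $(\epsilon,M,\rho)$-cut sequence affinely span $\mathbb R^d$, then $|\mathcal B(a)|\le K_d(M/\epsilon,\rho)$ for every $a$.*

*Proof.* Put $m=d+1$ and $\hat x_i=(x_i,1)\in\mathbb R^m$. Let $\hat\ell_j$ be the linear functional with $\hat\ell_j(x,1)=\ell_j(x)$. Divide each point by its violation, setting $y_i=\hat x_i/v_i$. For $j\in\mathcal B(a)$ we then have

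$$\hat\ell_j(y_j)=1,\qquad \hat\ell_j(y_i)\le0\quad(i>j),\qquad |\hat\ell_j(y_i)|\le d\rho\quad(a\le i\le j). \tag{3}$$

*Stages.* Choose $m$ of the vectors $\hat x_i$ whose determinant has the largest absolute value $V>0$. Divide them by $M$ to obtain an initial basis of $\mathbb R^m$. By (C1), every $|\hat\ell_j|$ is at most one on these basis vectors.

Scan $\mathcal B(a)$ in increasing order. If all coordinates of $y_j$ in the current basis lie in $[-2,2]$, assign $j$ to the current stage. Otherwise, take a basis vector whose coefficient exceeds two in absolute value, replace it by $y_j$, and begin a new stage with $j$.

Each exchange at least doubles the absolute determinant of the basis. This determinant starts at $V/M^m$. It never exceeds $V/\epsilon^m$, since every basis vector is some $\hat x_i$ divided by a number at least $\epsilon$. Hence there are at most $1+m\log_2(M/\epsilon)$ stages.

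*Size of a stage.* Let $j$ belong to a stage with basis $b_1,\dots,b_m$. Each $b_r$ is either an initial vector or some $y_i$ with $a\le i\le j$. Thus $|\hat\ell_j(b_r)|\le d\rho$ by (3).

The coordinate vectors of all $y_j$ in this stage lie in $[-2,2]^m$. Divide this cube into $q^m$ equal cells, where $q=\lfloor4md\rho\rfloor+1\le5md\rho$. If two indices $j<j'$ of the stage fell in one cell, then (3) would give

$$1\le\hat\ell_j(y_j-y_{j'})\le m\cdot d\rho\cdot\frac4q<1 .$$

A stage therefore contains at most $q^m$ indices. Multiplying the two bounds proves the lemma. ∎

**Theorem 1.** *Every $(\epsilon,M,\rho)$-cut sequence in $\mathbb R^d$ has length $N\le T_d(M/\epsilon,\rho)$.*

*Proof.* Conditions (C1)–(C3) survive restriction to the affine hull of the points, and $T_d$ increases with $d$. If the hull is a single point, then $N=1$. We may therefore assume that the points affinely span $\mathbb R^d$. Write $K=K_d(M/\epsilon,\rho)$.

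Fix $k\in\{2,\dots,N\}$ and set $j_0=0$. As long as $j_{r-1}<k-1$, restart at $a=j_{r-1}+1$ and use Lemma 2 to choose

$$j_r\in I_k\cap\mathcal B(j_{r-1}+1).$$

These indices increase strictly and lie in $I_k$. The process thus ends after $r\le d$ steps, and it can end only with $j_r=k-1$. In particular, the chain $(j_1,\dots,j_r)$ determines $k$.

By Lemma 3, each entry of a chain has at most $K$ possible values once its predecessor is given. There are consequently at most $K^r$ chains of length $r$, and

$$N\le1+K+\dots+K^d\le2K^d.\qquad∎$$

**Corollary 1.** *Under Assumption 1, with $0<\epsilon\le GD$, Algorithm 1 stops after at most $1+T_d(GD/\epsilon,1)$ oracle calls.*

*Proof.* Suppose the oracle is called at $x_1,\dots,x_{N+1}$. For $j\le N$ we have $\ell_j(x_j)>\epsilon$ and $\ell_j(x_{N+1})\le0$. As $\ell_j$ varies by at most $GD$ on $\Omega$, it follows that $|\ell_j|\le GD$ there. Convexity gives $\ell_j(x_i)\le h(x_i)=v_i$, and Lemma 1 gives (C3). The first $N$ iterations thus form an $(\epsilon,GD,1)$-cut sequence, and Theorem 1 applies. ∎

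## 5. Complexity for Some Classes of Cutting-Plane Methods

Throughout this section, $0<\epsilon\le GD$.

### 5.1 Non-smooth and Composite Minimization

Consider minimizing $\varphi+f$ over $\Omega$, where $f$ is convex and is accessed through subgradients of norm at most $G$. The case $\varphi=0$ is the textbook form of Kelley's method.

Starting from any $x_0\in\Omega$, the method forms

$$l_j(x)=f(x_j)+\langle u_j,x-x_j\rangle,\qquad f_k=\max_{0\le j<k}l_j ,$$

where $u_j\in\partial f(x_j)$. It takes $x_k$ to be the unique lexicographic minimizer of $(\varphi+f_k,\psi)$ on $\Omega$. It stops when $f(x_k)-f_k(x_k)\le\epsilon$, which certifies that $x_k$ is $\epsilon$-optimal.

**Corollary 2.** *Under Assumption 1, this method stops after at most $2+T_{d+1}(3GD/\epsilon,1)$ oracle calls.*

*Proof.* Suppose that iterations $1,\dots,N$ do not stop. Work in $\mathbb R^{d+1}$ with the points $(x_k,t_k)$, where $t_k=f_k(x_k)$, and the cuts $\ell_j(x,t)=l_j(x)-t$. The violation is $v_k=f(x_k)-t_k>\epsilon$, and (C2) holds with $\rho=1$.

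Lemma 1 gives (C3), with $X=\{(x,t):x\in\Omega,\ t\ge l_0(x)\}$ and $\Phi=(\varphi(x)+t,\psi(x))$.

The subgradient inequalities give $|f(x_j)-f(x_0)|\le GD$, and hence $|l_j(x_i)-f(x_0)|\le2GD$. From $l_0(x_i)\le t_i\le f(x_i)$ we get $|t_i-f(x_0)|\le GD$. Thus (C1) holds with $M=3GD$, and Theorem 1 applies. ∎

**Examples.** The single-cut L-shaped method with complete recourse is the case in which $f$ is the expected recourse cost. The bound depends on the first-stage dimension and on $GD/\epsilon$, but not otherwise on the number of scenarios or the size of the second stage. In regularized risk minimization, $\varphi$ is the regularizer and $f$ is the empirical loss. A strictly convex regularizer makes tie-breaking unnecessary.

### 5.2 The Fully Corrective Frank–Wolfe Method

Let $F:\mathbb R^d\to\mathbb R$ be convex and differentiable, with $\|\nabla F\|_2\le G$ on a compact convex set $\Omega$ of diameter at most $D$. Start from $p_0\in\Omega$. At iteration $k\ge1$, let $x_k$ be any minimizer of $F$ on $\operatorname{conv}\{p_0,\dots,p_{k-1}\}$. The Frank–Wolfe gap

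$$\gamma_k=\max_{p\in\Omega}\langle\nabla F(x_k),x_k-p\rangle$$

bounds $F(x_k)-\min_\Omega F$. The method adds a point $p_k\in\Omega$ with $\langle\nabla F(x_k),x_k-p_k\rangle\ge\gamma_k/\rho$. An exact linear minimization oracle corresponds to $\rho=1$.

**Corollary 3.** *We have $\gamma_k\le\epsilon$ for some $k\le1+T_{d+1}(\rho GD/\epsilon,\rho)$.*

*Proof.* We use the standard duality between this method and cutting planes. Suppose that $\gamma_k>\epsilon$ for all $k\le N$. Set

$$w_k=-\nabla F(x_k),\qquad t_k=\langle w_k,x_k\rangle,\qquad \ell_j(w,t)=\langle w,p_j\rangle-t .$$

Then $\ell_j(w_i,t_i)=\langle w_i,p_j-x_i\rangle$. This number is at most $GD$ in absolute value. It is nonpositive for $j<i$ by the optimality of $x_i$, and it is always at most $\gamma_i\le\rho v_i$. Also $v_i\ge\epsilon/\rho$. This proves (C1) and (C2), with $\epsilon/\rho$ in place of $\epsilon$.

Let $F^*$ be the convex conjugate of $F$. Put $\Phi(w,t)=F^*(-w)+t$ on the convex set $X$ where this is finite and $\ell_0\le0$. If $(w,t)\in X$ satisfies the cuts with index below $k$, then $t\ge\langle w,x_k\rangle$. The Fenchel–Young inequality now gives

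$$\Phi(w,t)\ge F^*(-w)+\langle w,x_k\rangle\ge-F(x_k).$$

Equality holds exactly when $-w=\nabla F(x_k)$ and $t=\langle w,x_k\rangle$. Hence $(w_k,t_k)$ is the unique minimizer, and Lemma 1 gives (C3). Apply Theorem 1 in $\mathbb R^{d+1}$. ∎

This bound requires no tie-breaking rule, no Lipschitz gradient, no strong convexity and no condition on the shape of $\Omega$.

### 5.3 A Restarted Level Method

The same bound holds for a method that does restart and discards its cuts between stages. The following is a simple form of the level methods with a fixed prox-center (Kiwiel, 1995; Lan, 2015).

Maintain bounds $\underline f\le\min_\Omega f\le\overline f$, initially $f(x_0)-GD$ and $f(x_0)$. While $\Delta=\overline f-\underline f>\epsilon$, choose any center $x^\circ$ and run Algorithm 1 with

$$\varphi(x)=\|x-x^\circ\|_2^2,\qquad h=f-(\underline f+\Delta/2),\qquad\text{tolerance }\Delta/4 .$$

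If it reports infeasibility, raise $\underline f$ by $\Delta/2$. Otherwise, set $\overline f$ to the value of $f$ at the returned point.

**Corollary 4.** *This method finds an $\epsilon$-optimal point with $O_d(\log^{d+1}(2GD/\epsilon))$ oracle calls.*

*Proof.* Each stage multiplies $\Delta$ by at most $3/4$. By Corollary 1, each stage uses at most $1+T_d(4GD/\epsilon,1)$ calls. ∎

## 6. Matching Lower Bounds

We show that the exponents in Corollaries 1 and 2 cannot be reduced. In both examples the master solutions are unique, and the function is differentiable wherever a cut is generated. The runs therefore involve no choices.

### 6.1 A Counter Made of Cuts

Fix an integer $p\ge1$. Let $R=2d+1$ and $\alpha_r=R^{r-p}$ for $0\le r\le p$, and put $\mathcal O=[\alpha_0,\infty)^d$.

A *state* is a vector $i\in\{0,\dots,p\}^d$. States are ordered lexicographically, and the last one is $i^*=(p,\dots,p)$. Write $|i|=\sum_ji_j$ and $\eta(i)=(\alpha_{i_1},\dots,\alpha_{i_d})$. For $i\ne i^*$, let $m=m(i)$ be the last position with $i_m<p$, and define

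$$L_i(\eta)=4^{-|i|}\Bigl[1-\tau_m-2\sum_{j<m}\tau_j\Bigr],\qquad \tau_j=\frac{\eta_j/\alpha_{i_j}-1}{2d}. \tag{4}$$

Finally, let $\Lambda=4^{dp+1}$ and $c=(1,\delta,\dots,\delta^{d-1})$.

**Lemma 4.** *For all sufficiently small $\delta\in(0,1/2]$, the following statements hold.*

- **(a)** *If $i'>i$, then $L_i(\eta(i'))\le0$.*
- **(b)** *If $i\ne i^*$, then $L_i(\eta(i))=4^{-|i|}>L_{i'}(\eta(i))$ for every $i'\notin\{i,i^*\}$.*
- **(c)** *For each state $i$, the point $\eta(i)$ is the unique minimizer on $\mathcal O$ of $\langle c,\eta\rangle+\Lambda\max\{0,\ L_{i'}(\eta):i'<i\}$.*
- **(d)** *We have $\|\nabla L_i\|_2\le R^p/\sqrt d$. Moreover, $L_i(\eta)<0$ whenever $\eta\in\mathcal O$ and $\eta_1\ge8d$.*

*Proof.* Call $\tau_m$ and the numbers $2\tau_j$, $j<m$, the *terms* of (4). On $\mathcal O$ every term exceeds $-1/d$. The bracket is therefore less than two, and it is negative if some term is at least two.

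At a grid point, $\tau_j=0$ if its $j$-th digit equals $i_j$. If that digit is $i_j+1$, then $\tau_j=1$. If it is larger still, then $\tau_j\ge R+1$.

(a) The states first differ at some position $j\le m(i)$. If $j=m(i)$, the earlier terms vanish and $\tau_j\ge1$. If $j<m(i)$, then $2\tau_j\ge2$. In either case the bracket is nonpositive.

(b) The equality is immediate, and (a) covers $i'<i$. Let $i'>i$ and $m=m(i')$, and suppose that the bracket of $L_{i'}$ is positive at $\eta(i)$. Then no term is at least two. It follows that $i_j\le i'_j$ for $j\ne m$ and that $i_m\le i'_m+1$.

If $i_m\le i'_m$, then $|i'|\ge|i|+1$, so $L_{i'}(\eta(i))<2\cdot4^{-|i|-1}$. If $i_m=i'_m+1$, then some earlier digit of $i'$ exceeds that of $i$, so $|i'|\ge|i|$. In this case $\tau_m=1$ and the bracket is less than one. Both cases give the claim.

(c) Fix $i$ and $\eta\in\mathcal O$. Put $y=\eta-\eta(i)$ and $w=\max\{0,L_{i'}(\eta):i'<i\}$. We claim that for each position $m$ there are constants $b_{mj}\ge0$, independent of $\eta$ and $\delta$, with

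$$A_m(y):=y_m+\sum_{j<m}b_{mj}y_j\ \ge\ -4^{dp}w. \tag{5}$$

If $i_m=0$, take $b_{mj}=0$ and use $\eta_m\ge\alpha_0$. Otherwise let $i'=(i_1,\dots,i_{m-1},i_m-1,p,\dots,p)<i$ and $e=\alpha_{i_m}-\alpha_{i_m-1}\in(0,1)$. Substituting into (4) gives

$$L_{i'}(\eta)=-4^{-|i'|}\Bigl[\frac{y_m}{e}+\sum_{j<m}\frac{y_j}{d\,\alpha_{i_j}}\Bigr]\le w,$$

which proves (5).

Write $\langle c,y\rangle=\sum_m\mu_mA_m(y)$, where $\mu_j=\delta^{j-1}-\sum_{m>j}\mu_mb_{mj}$. For small $\delta$, backward induction gives $0<\mu_j\le\delta^{j-1}$, and so $\sum_j\mu_j\le2$. There are finitely many states, so one threshold on $\delta$ serves for all of them.

If $w>0$, then $\langle c,y\rangle+\Lambda w\ge(\Lambda-2\cdot4^{dp})w>0$. If $w=0$, then every $A_m(y)\ge0$. Hence $\langle c,y\rangle\ge0$, with equality only for $y=0$. By (a), $w=0$ at $\eta(i)$.

(d) Each partial derivative is at most $1/(d\alpha_0)=R^p/d$ in absolute value. If $\eta_1\ge8d$, then $\tau_1\ge2$. ∎

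### 6.2 Convex Programs

**Theorem 2.** *Let $d\ge1$ and $\kappa\ge16^d$. There is an instance of (1) on a cube, with $\varphi$ linear, $h$ piecewise linear and $GD/\epsilon\le\kappa$, on which Algorithm 1 makes at least $(\log_2\kappa/(4d))^d$ oracle calls.*

*Proof.* Let $p=\lfloor\log_2\kappa/(4d)\rfloor$ and take

$$\Omega=[\alpha_0,1]^d,\qquad \varphi=\langle c,\cdot\rangle,\qquad h=\max_{i\ne i^*}L_i,\qquad \epsilon=4^{-dp}.$$

Suppose that the cuts $L_{i'}$ with $i'<i$ have been generated. By Lemma 4(a) and (c), the unique master solution is $\eta(i)$. If $i\ne i^*$, then by (b) the oracle returns the cut $L_i$, with violation $4^{-|i|}>\epsilon$. By induction, the method visits all $(p+1)^d$ states.

By (d), we may take $GD\le R^p\le4^{dp}$. Thus $GD/\epsilon\le16^{dp}\le\kappa$. ∎

### 6.3 Non-smooth Minimization

To gain one more logarithm, we place $p$ small counters at different corners of a polytope.

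**Theorem 3.** *Let $d\ge2$ and $\kappa\ge2^{21d}$. There are a polytope $\Omega\subset\mathbb R^d$, a piecewise linear convex $f$, a starting point and an $\epsilon$ with $GD/\epsilon\le\kappa$ such that the method of Section 5.1, with $\varphi=0$, queries at least*

$$\tfrac12\bigl(\log_2\kappa/(21d)\bigr)^{d+1}$$

*points before it queries an $\epsilon$-optimal one.*

*Proof.* Let $p=\lfloor\log_2\kappa/(21d)\rfloor$ and $\theta=2^{-8p-10}/d$. Take $\delta\le2^{-6p-7}$ small enough for Lemma 4.

*The domain.* Let $z_\sigma=4^{-\sigma}$ and $q_\sigma=(z_\sigma,z_\sigma^2,0,\dots,0)$, and put $q_\infty=0$. For $1\le\sigma\le p+1$, define affine coordinates $\xi^\sigma$ by

$$\xi^\sigma_1=x_2-\tfrac32z_\sigma x_1+\tfrac12z_\sigma^2,\qquad \xi^\sigma_2=x_2-3z_\sigma x_1+2z_\sigma^2,\qquad \xi^\sigma_j=x_j\quad(j\ge3).$$

At a point with $(x_1,x_2)=(z,z^2)$, the first two coordinates equal $(z-z_\sigma)(z-z_\sigma/2)$ and $(z-z_\sigma)(z-2z_\sigma)$. They vanish at $q_\sigma$ and are at least $z_\sigma^2/8$ at every other $q_\tau$. Set

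$$\Omega=\{x\in[0,1]^d:\xi^\sigma(x)\ge0\text{ for all }1\le\sigma\le p+1\},\qquad \eta^\sigma=\alpha_0\mathbf 1+\xi^\sigma/\theta .$$

Each $\eta^\sigma$ is an affine bijection of $\mathbb R^d$ that maps $\Omega$ into $\mathcal O$.

For $1\le\tau\le p$, let $U_\tau=\{x:\xi^\tau(x)\in[0,\theta]^d\}$. This cell contains the points $x^{\tau,i}$ defined by $\eta^\tau(x^{\tau,i})=\eta(i)$. Also put $U_0=\{q_0\}$ and $U_\infty=\{q_\infty\}$.

Solving for $x$ shows that $\|x-q_\tau\|_\infty\le4^p\theta$ on $U_\tau$. Each $\xi^\sigma_j$ therefore differs on $U_\tau$ from its value at $q_\tau$ by at most $2\cdot4^p\theta$. By the choice of $\theta$, we get $U_\tau\subseteq[0,1]^d$, and

$$\xi_1^\sigma,\ \xi_2^\sigma\ \ge\ z_\sigma^2/16\ \ge\ 8d\theta\qquad\text{on }U_\tau,\quad\sigma\ne\tau .$$

Consequently $U_\tau\subseteq\Omega$. By Lemma 4(d),

$$L_i\circ\eta^\sigma<0\quad\text{on }U_\tau\qquad\text{for all }i\ne i^*\text{ and }\sigma\ne\tau. \tag{6}$$

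*The function.* Define the *planes* $P_\sigma=z_\sigma\langle c,\xi^\sigma\rangle-z_\sigma^3$ for $1\le\sigma\le p+1$. Let $f$ be the maximum of these planes and of the *counter pieces*

$$P_\sigma+\Lambda\,L_i\circ\eta^\sigma\qquad(1\le\sigma\le p,\ i\ne i^*).$$

Write $P^\circ_\sigma=z_\sigma\xi^\sigma_1-z_\sigma^3$, so that $|P_\sigma-P^\circ_\sigma|\le\delta$ on $\Omega$. Direct substitution gives

$$P^\circ_\sigma(q_\tau)\ \begin{cases}\le-32z_\tau^3,&\sigma<\tau,\\ =-z_\tau^3,&\sigma=\tau,\\ =\frac{19}{128}z_\tau^3,&\sigma=\tau+1,\\ \le\frac1{16}z_\tau^3,&\sigma>\tau+1.\end{cases}$$

For $0\le\tau\le p$, each $P_\sigma$ differs on $U_\tau$ from $P_\sigma^\circ(q_\tau)$ by at most $\delta+4^p\theta/2\le z_\tau^3/64$. The following therefore hold on $U_\tau$:

- **(i)** $P_\tau>P_\sigma$ for all $\sigma<\tau$.
- **(ii)** $P_{\tau+1}$ is strictly the largest plane, and $z_\tau^3/8<P_{\tau+1}\le1$.

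At $q_\infty$ we have $P_\sigma\le-z_\sigma^3/2+\delta\le0$. Together with (6), this gives $\min_\Omega f\le0$. Set $\epsilon=z_p^3/8$.

*The run.* Start at $q_0$. By (6) and (ii), the oracle returns $P_1$ and a value above $\epsilon$. We show by induction that the method then visits $x^{\sigma,i}$ for $\sigma=1,\dots,p$, running through all states $i$ in order for each $\sigma$.

Just before the visit to $x^{\sigma,i}$, the model consists of $P_1,\dots,P_\sigma$, all pieces of earlier counters, and the pieces $i'<i$ of counter $\sigma$. It is therefore at least

$$P_\sigma+\Lambda\max\{0,\ L_{i'}\circ\eta^\sigma:i'<i\}. \tag{7}$$

By (6), (i) and Lemma 4(a), both the model and (7) equal $P_\sigma$ at $x^{\sigma,i}$. Up to an additive constant, $P_\sigma=z_\sigma\theta\langle c,\eta^\sigma\rangle$, with $z_\sigma\theta\le1$. Lemma 4(c) thus shows that $x^{\sigma,i}$ is the unique minimizer of (7) on $\Omega$. It is then also the unique minimizer of the model.

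If $i\ne i^*$, piece $i$ of counter $\sigma$ has value $P_\sigma+\Lambda4^{-|i|}\ge15$ at this point. By Lemma 4(b), (6) and (ii), it is the unique maximal piece of $f$. If $i=i^*$, then Lemma 4(a), (6) and (ii) show that the unique maximal piece is $P_{\sigma+1}$, with value above $\epsilon$. This completes the induction.

None of these $p(p+1)^d\ge\frac12(p+1)^{d+1}$ points is $\epsilon$-optimal.

*The scale.* The linear part of $\xi^\sigma$ has operator norm at most two. By Lemma 4(d), we may take $G=1+2\Lambda R^p/(\theta\sqrt d)$ and $D=\sqrt d$. Hence $GD/\epsilon\le3\Lambda R^p/(\theta\epsilon)$, and

$$\log_2(GD/\epsilon)\le4dp+d+14p+17\le21dp\le\log_2\kappa .\qquad∎$$

## 7. Discussions and Comparisons

**The role of tie-breaking.** Assumption 1.b cannot simply be dropped. Let $d\ge2$, $\Omega=[-2,2]^d$, $\varphi=0$, $h(x)=\|x\|_2-1$ and $\epsilon\le1/2$. Choose unit vectors $u_1,\dots,u_N$ at mutual distance at least $2\sqrt\epsilon$, with $N=\Omega_d(\epsilon^{-(d-1)/2})$.

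The point $x_k=(1+2\epsilon)u_k$ has violation $2\epsilon$ and generates the cut $\langle u_k,x\rangle\le1$. It satisfies all the other cuts, since $(1+2\epsilon)(1-2\epsilon)\le1$. These points thus form a valid run if arbitrary master solutions are allowed. A fixed selection rule changes the worst case from polynomial to polylogarithmic.

**Comparison with the classical bounds.** Corollaries 1 and 2 replace the upper bound $\epsilon^{-d}$ by a power of $\log(1/\epsilon)$. Theorem 3 raises the power of the logarithm in the classical lower bound from one to $d+1$. Unlike the example in Nesterov (2004), it does not rely on an unfavorable choice among master solutions.

**Comparison with RSG.** The bounds for RSG are dimension-free and depend on the growth of the objective. Ours depend on the dimension and hold for every Lipschitz convex function. In RSG, an error bound controls all subgradients relative to the gap. Here Lemma 2 controls only one cut of $I_k$ for each restart index. This is why the restarts must be nested, and Section 6 shows that the resulting extra logarithms do occur.

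**What is not settled.** The upper bounds contain a factor $d^{O(d^2)}$, which the lower bounds do not match. The results give the exact order in $\epsilon$ for each fixed $d$, but not the exact joint dependence on $d$ and $\epsilon$. They count oracle calls and assume that master problems are solved exactly, with all cuts of a run retained. We do not claim that the exponents in Corollaries 3 and 4 are optimal.

## 8. Conclusion

With consistent tie-breaking, Kelley's method needs $\Theta_d(\log^d(1/\epsilon))$ oracle calls in the worst case for convex programs. For non-smooth minimization in dimension $d\ge2$, it needs $\Theta_d(\log^{d+1}(1/\epsilon))$. The upper bounds follow by restarting the analysis and counting, stage by stage, the cuts whose size matches the violations. The same count gives polylogarithmic guarantees for the fully corrective Frank–Wolfe method and for a restarted level method.

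## References

N. Amenta. Helly-type theorems and generalized linear programming. *Discrete & Computational Geometry*, 12, 1994.

B. Awerbuch and R. Kleinberg. Online linear optimization and adaptive routing. *Journal of Computer and System Sciences*, 74, 2008.

E. W. Cheney and A. A. Goldstein. Newton's method for convex programming and Tchebycheff approximation. *Numerische Mathematik*, 1, 1959.

Y. Drori and M. Teboulle. An optimal variant of Kelley's cutting-plane method. *Mathematical Programming*, 160, 2016.

M. Jaggi. Revisiting Frank–Wolfe: projection-free sparse convex optimization. *ICML*, 2013.

L. Jiang, K. Tang, and Z. Zhang. Optimal parameter-free first-order methods for convex optimization with unknown growth and smoothness. arXiv:2607.11878, 2026.

J. E. Kelley. The cutting-plane method for solving convex programs. *Journal of the SIAM*, 8, 1960.

K. C. Kiwiel. Proximal level bundle methods for convex nondifferentiable optimization, saddle-point problems and variational inequalities. *Mathematical Programming*, 69, 1995.

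V. Klee and G. J. Minty. How good is the simplex algorithm? In *Inequalities III*, Academic Press, 1972.

S. Lacoste-Julien and M. Jaggi. On the global linear convergence of Frank–Wolfe optimization variants. *NIPS*, 2015.

G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. *Mathematical Programming*, 149, 2015.

G. Lan. Complexity of stochastic dual dynamic programming. *Mathematical Programming*, 191, 2022.

C. Lemaréchal, A. Nemirovskii, and Y. Nesterov. New variants of bundle methods. *Mathematical Programming*, 69, 1995.

Z. Lin and Z. Zhang. Proximal bundle methods: global linear convergence under piecewise smoothness and universal acceleration. arXiv:2609.11480, 2026.

A. Mutapcic and S. Boyd. Cutting-set methods for robust convex optimization with pessimizing oracles. *Optimization Methods and Software*, 24, 2009.

Y. Nesterov. *Introductory Lectures on Convex Optimization*. Kluwer, 2004.

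T. Radzik. Newton's method for fractional combinatorial optimization. *FOCS*, 1992.

C. H. Teo, S. V. N. Vishwanathan, A. Smola, and Q. V. Le. Bundle methods for regularized risk minimization. *Journal of Machine Learning Research*, 11, 2010.

T. Yang and Q. Lin. RSG: Beating subgradient method without smoothness and strong convexity. *Journal of Machine Learning Research*, 19, 2018. arXiv:1512.03107.

S. Zhang and X. A. Sun. Stochastic dual dynamic programming for multistage stochastic mixed-integer nonlinear optimization. *Mathematical Programming*, 196, 2022.

S. Zhou, S. Gupta, and M. Udell. Limited memory Kelley's method converges for composite convex and submodular objectives. *NeurIPS*, 2018.
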